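\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{invariant}{Invariant}
\newtheorem{question}{Question}
\newcommand{\eps}{\varepsilon}
\newcommand{\BigOh}{\mathcal{O}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\cut}{\operatorname{cap}}
\newcommand{\vio}{\operatorname{vio}}

\title{Dynamic Out-Orientations and Densest Subgraphs\\ with Almost Optimal Dependence on the Accuracy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how fast the update time of fully dynamic out-orientation and densest subgraph algorithms has to grow as their approximation factor $1+\eps$ approaches one. The best known bounds are $\eps^{-6}\polylog n$ in the worst case and $\eps^{-4}\polylog n$ amortised. We show that the answer is $1/\eps$, up to a factor $n^{o(1)}$.

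Firstly, we give a deterministic algorithm with worst-case update time $\eps^{-1}n^{o(1)}$. It maintains a $(1+\eps)$-approximate densest subgraph, and a $(1+\eps)$-approximation of the local density of every vertex. A combinatorial variant has worst-case update time $\eps^{-2}\polylog n$.

Secondly, within the same bounds, now amortised, we maintain an explicit orientation with out-degree at most $(1+\eps)\alpha+2$, where $\alpha$ is the current arboricity. In particular, an orientation within an additive $2$ of the optimum can be maintained in amortised time $n^{1+o(1)}$ on every graph.

Thirdly, the exponent of $1/\eps$ cannot be lowered. For explicit orientations this holds unconditionally. For estimating the density it holds under the $k$-Cycle hypothesis.

The main tool is an algorithm for local flows in directed graphs whose running time is almost linear in the size of the part of the graph that the flow fills.
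\end{abstract}

\section{Introduction}

A dynamic orientation algorithm directs the edges of a graph $G=(V,E)$ that undergoes insertions and deletions, and tries to keep all out-degrees small. How small they can be is governed by the maximum subgraph density $\rho=\max_S |E[S]|/|S|$. The best possible maximum out-degree is $\rho$ if an edge may be split between its two directions, and $\lceil\rho\rceil$ if it may not. One data structure therefore serves two purposes. It tracks the densest subgraph, and it supplies the orientation on which many dynamic algorithms for sparse graphs are built.

Sawlani and Wang~\cite{SW20} showed that $\rho$ can be approximated within $1+\eps$ in polylogarithmic worst-case update time. Chekuri, Christiansen, Holm, van der Hoog, Quanrud, Rotenberg and Schwiegelshohn~\cite{CCH} made the orientation explicit and lowered the running time. In both works, accuracy is expensive: the update time is proportional to $\eps^{-6}$ in the worst case, and the best amortised bound is proportional to $\eps^{-4}$. An orientation with constant additive error needs $\eps\approx1/\alpha$. For such an orientation, these bounds are worse than recomputing from scratch as soon as the graph is moderately dense. The static problem, by contrast, can be solved in time $\eps^{-1}\polylog n$ per edge~\cite{CQT}. This leads to the following question.

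\begin{question}\label{q}
What is the least $c$ such that a $(1+\eps)$-approximation can be maintained under insertions and deletions in time $\eps^{-c}n^{o(1)}$ per update?
\end{question}

\subsection{Our Contribution}

We show that $c=1$. Write
\[
T(\eps)=\min\{\eps^{-1}n^{o(1)},\ \eps^{-2}\polylog n\},
\]
where the hidden factors do not depend on $\eps$. In deterministic \emph{worst-case} update time $\BigOh(T(\eps))$ we maintain (Theorem~\ref{thm:worst}):
\begin{enumerate}
\item A $(1+\eps)$-approximation of $\rho$, and a subgraph of density at least $\rho/(1+\eps)$.
\item Query access to a fractional orientation in which the out-degree of every vertex is within a factor $1+\eps$ of its local density.
\end{enumerate}
In deterministic \emph{amortised} update time $\BigOh(T(\eps))$ we maintain (Theorem~\ref{thm:explicit}):
\begin{enumerate}\setcounter{enumi}{2}
\item An explicit orientation with maximum out-degree at most $(1+\eps)\alpha+2$.
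\end{enumerate}
In the other direction we prove (Theorems~\ref{thm:lbflips} and~\ref{thm:lbcycle}):
\begin{enumerate}\setcounter{enumi}{3}
\item Every explicit orientation with that guarantee needs $\Omega(1/\eps)$ amortised flips per update.
\item Under the $k$-Cycle hypothesis, no algorithm approximates $\rho$ in amortised time $\eps^{-1+\gamma}n^{o(1)}$ for a constant $\gamma>0$.
\end{enumerate}
Table~\ref{tab} compares these results with earlier work.

\subparagraph{Densest Subgraph}
Our bound interpolates between the two known extremes, which are subpolynomial time for constant $\eps$ and almost linear time for exact answers on sparse graphs. The \emph{local densities} describe the whole density decomposition of the graph~\cite{Fuj,DCS}. They were previously maintained through the algorithm of~\cite{CCH}, see~\cite{CHR}.

\subparagraph{Nearly Optimal Orientations}
If the arboricity never exceeds $\alpha_{\max}$, we maintain out-degree at most $\lceil\rho\rceil+2$ in amortised time $\alpha_{\max}n^{o(1)}$ (Corollary~\ref{cor:additive}). The bound obtained from~\cite{CCH} is $\alpha_{\max}^6\polylog n$, in the worst case.

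\subparagraph{Limits of our results}
For constant $\eps$, earlier algorithms have fewer logarithmic factors than ours. Our bound for explicit orientations is only amortised, whereas that of~\cite{CCH} holds in the worst case. We do not know whether the factor $n^{o(1)}$ in the first term of $T(\eps)$ can be made polylogarithmic.

\begin{table}[ht]
\centering\small
\begin{tabular}{l|l|l|l}
\textbf{Problem} & \textbf{Previous work} & \textbf{This paper} & \textbf{Lower bound}\\ \hline\hline
density, worst case & $\eps^{-6}\log^3n\log\rho$ \cite{CCH} & $T(\eps)$ & $\eps^{-1+o(1)}$ ($k$-Cycle)\\ \hline
density, amortised & $\eps^{-4}\log^2n\log\rho$ \cite{CCH} & $T(\eps)$ & $\eps^{-1+o(1)}$ ($k$-Cycle)\\
 & $\eps^{-5}\log n$ \cite{DDGW} & & \\ \hline
out-degree $(1+\eps)\alpha+2$ & $\eps^{-6}\log^3n\log\alpha$ \cite{CCH} & $T(\eps)$ amortised & $\Omega(1/\eps)$
\end{tabular}
\caption{Update times, with $T(\eps)=\min\{\eps^{-1}n^{o(1)},\eps^{-2}\polylog n\}$.}\label{tab}
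\end{table}

\subparagraph{Related work on dynamic orientations}
Brodal and Fagerberg~\cite{BF} introduced the problem and achieved out-degree $\BigOh(\alpha_{\max})$. Recent work, starting with Hiken and Wein~\cite{HW}, has brought the amortised cost of such constant-factor approximations below $\log n$ on sparse graphs. Bhattacharya, Henzinger, Nanongkai and Tsourakakis~\cite{BHNT} maintained a $(4+\eps)$-approximation of $\rho$. Christiansen and Rotenberg~\cite{CR} obtained out-degree $(1+\eps)\alpha+2$ in time polynomial in $\alpha$, $\log n$ and $1/\eps$. De Man, Dhulipala, Gowda and Wang~\cite{DDGW} recently lowered the dependence on $n$ for $(1+\eps)$-approximate densest subgraph.

\section{Notation and overview of techniques}

The graph $G$ is simple, has $n$ vertices, and is initially empty. We assume that $n$ exceeds a large constant and that $n^{-3}\le\eps\le1$. At the lower end of this range the density is already determined exactly. Logarithms are binary.

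A \emph{fractional orientation} splits the unit weight of each edge between its endpoints, and the out-degree of a vertex is the weight it holds. All fractional orientations that minimise the sum of squared out-degrees have the same out-degrees. These are the \emph{local densities} $\rho^*(v)$, and $\max_v\rho^*(v)=\rho\le\alpha$~\cite{Fuj,DCS}. In such an optimal orientation, an edge whose endpoints have different local densities is held entirely by the smaller one. It follows that $\rho^*(v)\ge1/2$ unless $v$ is isolated.

As in~\cite{SW20,CCH}, we orient the multigraph $G^b$ that has $b$ copies of each edge. We store only the number of copies in each direction. We write $d^+(v)$ for the out-degree in $G^b$, so that $d^+(v)/b$ is an out-degree in a fractional orientation of $G$. A function applied to a set denotes its sum over the set, and $y_+=\max\{y,0\}$.

\paragraph{Local conditions and previous work.}
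Earlier algorithms require that $d^+(u)$ is not much larger than $d^+(v)$ whenever a copy is directed from $u$ to $v$. The error in this condition accumulates along paths of length about $\eps^{-1}\log n$. Each edge may therefore only err by about $\eps^2/\log n$, which forces $b\approx\eps^{-2}\log n$. Every copy of a new edge then starts its own chain of flips, and this accounts for the remaining powers of $\eps$.

\paragraph{Our key idea.}
We give each vertex a \emph{level}, and require that no copy is directed to a lower level. This condition is exact, so nothing accumulates along paths. All error is put in the relation between the level of a vertex and its own out-degree, and $b=\eps^{-1}\polylog n$ suffices.

A batch of $B$ updates displaces $bB$ copies. We route them together, as a flow inside each level. A set of vertices that cannot get rid of its surplus moves up, and a set that cannot cover its deficit moves down. Each repair widens the permitted range of out-degrees slightly, so every vertex has fresh room, about one unit per edge that it holds. The flows therefore fill a region with only about $bB$ edges.

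It remains to compute such a flow in time almost linear in the region it fills. We do not know this region in advance, so a static flow algorithm does not apply. Distance labels find the region, but lose a factor $b$. To avoid this loss, we let a dynamic interior point method decide where to explore. Every explored vertex has a tiny outlet with a reward for using it. Whenever the outlet holds enough flow, we hand that flow irrevocably to an unexplored neighbour. A vertex is explored only after it has been filled in this way, and this pays for the exploration.

\subsection{Parameterisation of the Algorithm}

Set
\[
K=\lceil2\log n\rceil,\qquad r=\lceil10\log n\rceil,\qquad L=(K+1)r,\qquad b=\lceil24L/\eps\rceil .
\]
Then $2^r>4b\,2^K$. Define thresholds by $\theta_j=0$ for $j\le0$ and
\[
\theta_{j+1}=\theta_j+1+\lfloor\theta_j/b\rfloor\qquad(j\ge0).
\]
For all $j$ we have $\theta_{j+1}+b\le(1+1/b)(\theta_j+b)$. For $j\ge0$ we also have $\theta_{j+1}-\theta_j>\theta_j/b$. Hence $\theta_J>bn$ for some $J=\BigOh(b\log n)$. We tabulate the thresholds up to index $J+L$ in advance.

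Each vertex has a level $\pi(v)\in\{0,\dots,J\}$, initially $0$. We maintain two invariants.

\begin{invariant}\label{inv:order}
If a copy is directed from $u$ to $v$, then $\pi(u)\le\pi(v)$.
\end{invariant}

\begin{invariant}[with tolerance $i$]\label{inv:tol}
Every vertex $v$ satisfies $\theta_{\pi(v)-i}\le d^+(v)\le\theta_{\pi(v)+i}$.
\end{invariant}

The empty graph satisfies both with tolerance $0$. The tolerance will never exceed $L$.

\section{A Structural Theorem}

We first show that the invariants give all the approximations we want.

\begin{theorem}\label{thm:struct}
Suppose that both invariants hold, with tolerance $L$, and that $G$ has an edge.
\begin{enumerate}
\item For every $v$, the numbers $d^+(v)/b$ and $\rho^*(v)$ are within a factor $1+\eps$ of each other.
\item Let $j$ be the highest occupied level and $S$ its vertex set. Then
\[
\rho\le\theta_{j+L}/b\le(1+\eps)\,|E[S]|/|S|\le(1+\eps)\rho.
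\]
\end{enumerate}
\end{theorem}

\begin{proof}
We claim that $\theta_{\pi(v)-L}\le b\rho^*(v)\le\theta_{\pi(v)+L}$ for all $v$. Fix a level $j$.

For the upper bound, let $c=\theta_{j+L}/b$ and suppose that $A=\{v:\pi(v)\le j,\ \rho^*(v)>c\}$ is not empty. Let $E_A$ be the set of edges that meet $A$ and have local density above $c$ at both ends. In an optimal orientation, $A$ holds weight only on $E_A$, so $|E_A|>c|A|$. An endpoint of such an edge that lies outside $A$ has level above $j$. By Invariant~\ref{inv:order}, all copies of the edge therefore have their tail in $A$. So $d^+(A)>\theta_{j+L}|A|$, contradicting Invariant~\ref{inv:tol}.

For the lower bound, let $c=\theta_{j-L}/b$ and suppose that $A=\{v:\pi(v)\ge j,\ \rho^*(v)<c\}$ is not empty. Let $E_A$ be the set of edges that meet $A$ and have level at least $j$ at both ends. Every copy with its tail in $A$ belongs to such an edge, so $|E_A|\ge c|A|$. An endpoint outside $A$ has local density at least $c$, so an optimal orientation gives all of $E_A$ to $A$. Then $\rho^*(A)\ge c|A|$, a contradiction. This proves the claim.

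Now let $x=\theta_{j-L}/b$ and $y=\theta_{j+L}/b$. Then
\[
y+1\le(1+1/b)^{2L}(x+1)\le(1+\eps/6)(x+1).
\]
If $y\ge1/2$, this gives $x\ge y(1-\eps/3)/(1+\eps/6)\ge y/(1+\eps)$.

For a non-isolated $v$ at level $j$, both $d^+(v)/b$ and $\rho^*(v)\ge1/2$ lie in $[x,y]$. For an isolated $v$ both are zero. This proves the first item. For the highest level, the claim gives $y\ge\rho\ge1/2$. Every copy with its tail in $S$ also has its head in $S$, so $|E[S]|=d^+(S)/b\ge x|S|$. This proves the second item.
\end{proof}

\section{A Simple Algorithm for Local Flows}\label{sec:simple}

A \emph{network} is a directed graph with integer capacities $1\le u(a)\le U$ and an integer \emph{supply} $s(v)$ at each vertex. Vertices with positive supply are \emph{sources}, and those with negative supply are \emph{sinks}. Write $s^+=s_+$ and $s^-=(-s)_+$. We are given the list of sources, which we assume is not empty. We can look up supplies, and read the out-arcs of a vertex one at a time. The parameter $N$ is sufficiently large and bounds $U$, $\sum_v|s(v)|$ and the numbers of vertices and arcs.

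A \emph{flow} $f$ is integral, respects the capacities, and has a net outflow between $0$ and $s(v)$ at each $v$. Its value $|f|$ is the total net outflow of the sources. The \emph{remaining supply} of $v$ is $s(v)$ minus its net outflow, and $v$ is \emph{full} if this is non-negative. If $Y$ is the set of full vertices, the \emph{size} of $f$ is
\[
W(f)=|f|+|Y|+(\text{number of arcs with both ends in }Y).
\]
For $R\subseteq Y$, let $\err(f,R)$ be the residual capacity of the arcs leaving $R$, plus the positive remaining supply outside $R$. Equivalently,
\begin{equation}\label{eq:err}
\err(f,R)=\cut(R)-|f|,\qquad \cut(R)=s^+(V\setminus R)+s^-(R)+u(\text{arcs leaving }R).
\end{equation}
The \emph{local flow problem} with integer parameter $1\le\lambda\le N$ asks for $f$ and $R\subseteq Y$ with $\err(f,R)=\BigOh(W(f)/\lambda)$. An algorithm may only read the out-arcs of vertices that end up full.

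\begin{lemma}\label{lem:simple}
The local flow problem can be solved deterministically in time $\BigOh(U\lambda W(f)\log N)$.
\end{lemma}

\begin{proof}
We use distance labels~\cite{AO}, capped at $h=U\lambda+1$. All labels start at $0$. A residual arc is \emph{admissible} if the label drops by one along it. While some source has positive remaining supply and label below $h$, walk from it along admissible arcs.
\begin{itemize}
\item On reaching a vertex that is not full, send one unit along the walk.
\item On reaching a full vertex with no admissible arc, raise its label by one and step back. At label $0$ this needs no inspection of arcs.
\end{itemize}
Labels never drop by more than one along a residual arc. Only full vertices have positive labels, and full vertices stay full.

\subparagraph{Time spent.}
There are at most $h|Y|$ label increases, and $|f|$ augmentations of length at most $h$. With the usual pointer to the current arc, a vertex passes over each of its residual arcs at most once per label. So it suffices to show that only $\BigOh(W(f))$ arcs are ever inspected. This is clear for arcs and reverse arcs inside $Y$, and for the current arcs. An arc into a vertex outside $Y$ is passed over only if it is saturated. Flow never leaves such a vertex, so there are at most $|f|$ of these arcs. The factor $\log N$ pays for dictionaries.

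\subparagraph{The cut.}
For $2\le k\le h$, let $R_k$ be the set of vertices with label at least $k$. It contains all sources with positive remaining supply. A residual arc leaving $R_k$ joins the labels $k$ and $k-1\ge1$, so it lies inside $Y$. Thus $\sum_k\err(f,R_k)\le U\,W(f)$, and the best $R_k$ has error at most $W(f)/\lambda$. All arcs out of $R_2$ have been inspected, so we can find this set within the time bound.
\end{proof}

\subparagraph{Related Work}
Flows with bounded labels, and the cuts between their layers, are standard in local algorithms~\cite{OZ,HRW,SW19}. The only extra care needed here is to read long adjacency lists lazily.

\section{An Improved Algorithm for Local Flows}\label{sec:ipm}

In our application $U=b$. We now remove the factor $U$, using two published results. The first is that maximum flows and minimum cuts in a graph with $m$ arcs and capacities at most $N$ can be computed deterministically in time $m^{1+o(1)}\polylog N$~\cite{CKL22,BCK23}. The second is the min-ratio cycle solver of Chen, Kyng, Liu, Meierhans and Probst Gutenberg. A \emph{circulation} below may take either sign on each arc.

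\begin{theorem}[\cite{CKLMP}]\label{thm:solver}
There are $\kappa=N^{-o(1)}\le1$ and a deterministic data structure with the following behaviour, where $\xi=\kappa/8$. It stores a growing multigraph of size $\poly(N)$. Each arc has a value $x(a)$, a length $\ell(a)>0$ and a gradient $g(a)$, with $\ell$, $1/\ell$ and $|g|$ bounded by $\poly(N)$. It supports insertions, updates to the three numbers on an arc, and \emph{steps}. A step does one of two things.
\begin{enumerate}
\item It certifies that $g^\top\Delta\ge-\frac12\sum_a\ell(a)|\Delta(a)|$ for every circulation $\Delta$.
\item It adds to $x$ a circulation $\Delta$ with $g^\top\Delta=-\kappa\xi$ and $\sum_a\ell(a)|\Delta(a)|\le\xi$. It then \emph{reports} some arcs with their values. These include every arc whose value has moved by more than $\xi/\ell(a)$ since it was last updated or reported.
\end{enumerate}
Any $t$ operations, including their reports, take total time $tN^{o(1)}$.
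\end{theorem}

The published structure has a fixed vertex set and admits lengths that are quasi-polynomial in its size. To get the form above, start it on $2^{\sqrt{\log N}}$ vertices, and rebuild it whenever the graph has doubled. Changing a value amounts to storing an offset.

\subsection{The exploration}

Let $\eta=1/\lambda$ and $\delta=N^{-4}$. We grow a set $X$ of vertices, which initially consists of the sources. We \emph{scan} arcs from the out-lists of $X$. A scanned arc is \emph{inner} if its head is in $X$, and \emph{outer} otherwise. The data structure stores a graph $H$ on $X\cup\{z\}$, where $z$ is a new vertex. Its arcs are:
\begin{enumerate}
\item[(a)] the inner arcs;
\item[(b)] a \emph{supply arc} $(z,v)$ of capacity $s(v)$ for each source $v$;
\item[(c)] a \emph{gate} $(v,z)$ of capacity $3\eta$ for each $v\in X$. A gate starts \emph{open} and may later be \emph{closed}.
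\end{enumerate}
Every arc of $H$ and every outer arc has a value $x(a)$, which starts at $0$. Let $m$ be the number of these arcs. The value of an outer arc is a multiple of $\eta$ in $[0,u(a)]$. Values in $H$ may leave $[0,u(a)]$, and $\vio$ denotes the sum of their distances to these intervals. We maintain:
\begin{equation}\label{eq:cons}
\text{the net inflow of }v\text{ equals }s^-(v)\text{ if }v\in X,\text{ and is at most }s^-(v)\text{ otherwise.}
\end{equation}
Whenever the head $v$ of an outer arc has inflow exactly $s^-(v)$, possibly zero, it joins $X$ at once. It receives a gate, and the scanned arcs into it become inner and keep their values.

\paragraph{Deliveries.}
Suppose that the open gate of $v$ is reported with value at least $2\eta$. We continue along the out-list of $v$ from the arc where we last stopped, and look for an outer arc $a$ with $x(a)<u(a)$. If we find one, we move $\eta$ from the gate to $a$. We call this a \emph{delivery}. If the list runs out, we close the gate. Both actions preserve~\eqref{eq:cons}.

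If the gate of $v$ is closed, then all out-arcs of $v$ are scanned, and the outer ones are saturated. Let $c$ be $\eta$ times the number of deliveries. Then
\begin{equation}\label{eq:c}
c=s^-(X)+x(\text{outer arcs}),\qquad x(\text{supply arcs})=c+x(\text{gates}).
\end{equation}

\paragraph{The potential.}
Put $w(y)=1/(\delta+y_+)$ and $\phi(y)=\int_y^Nw(t)\,dt$. For an arc $a$ of $H$ define
\[
P_a(y)=\phi(y)+\phi(u(a)-y)-\beta_ay,
\]
where $\beta_a=3\lambda$ for open gates and $\beta_a=0$ otherwise. Let $\Phi=\sum_aP_a(x(a))$. If $\tilde x(a)$ is the value of $a$ at its last update, we give it the gradient and length
\[
g(a)=P_a'(\tilde x(a)),\qquad \ell(a)=w(\tilde x(a))+w(u(a)-\tilde x(a)).
\]
The algorithm performs steps until it receives a certificate. After each step it treats the reported gates as above, and updates all reported arcs.

\begin{lemma}\label{lem:progress}
At all times $\vio\le1/N$. The exploration ends in time $(m+\lambda c)N^{o(1)}$, and then every open gate has $\tilde x<2\eta$.
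\end{lemma}

\begin{proof}
Before a step, $|x(a)-\tilde x(a)|\le\xi/\ell(a)$ for all $a$. During the step this distance stays at most $2\xi/\ell(a)$. An open gate with $\tilde x<2\eta$ has length at least $1/(3\eta)$, so its value stays below $3\eta$. A single delivery thus brings a reported value back below $2\eta$. By induction, open gates have $\tilde x<2\eta$ before every step.

The function $1/w$ is $1$-Lipschitz. So each of the two terms of $\ell(a)$, evaluated at any point of the step, is within a factor $1\pm4\xi$ of its value at $\tilde x(a)$. Hence $|P_a'-g(a)|\le4\xi\ell(a)$ throughout the step. The step therefore changes $\Phi$ by at most $-\kappa\xi+4\xi^2=-\kappa\xi/2$.

Three other events can raise $\Phi$. A new arc of $H$ has a value in $[0,u(a)]$ and adds at most $2\phi(0)=\BigOh(\log N)$. A delivery adds at most $\eta w(\eta)+3\le4$. Closing a gate adds at most $9$. The total increase is $\BigOh(m\log N+\lambda c)$.

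If $y$ has distance $e$ from $[0,u(a)]$, then $P_a(y)\ge e/\delta-e-(9+3\lambda e)\ge e/(2\delta)-9$. So
\[
\Phi\ge\vio/(2\delta)-9m.
\]
We have $m\le3N$. As long as $c\le2N$, the total increase is $\BigOh(N^2)$, so $\vio=\BigOh(\delta N^2)\le1/N$. Then~\eqref{eq:c} gives $c\le s^+(V)+\vio\le N+1$, so $c$ never gets above $2N$. Finally, the number of steps is $\BigOh\big((m\log N+\lambda c)/(\kappa\xi)\big)$, and Theorem~\ref{thm:solver} gives the time bound.
\end{proof}

\subsection{Extracting a flow and a cut}

The values $x$ are fractional and slightly infeasible. We use them only to show that we have scanned enough arcs.

\begin{lemma}\label{lem:flow}
In time $mN^{o(1)}$ we can find a flow $f$ on the scanned arcs with $|f|\ge c-1/N$, for which all of $X$ is full.
\end{lemma}

\begin{proof}
Let $\iota(v)$ be the net inflow of $v$ under $x$. Then $\iota(V)=c$, and $0\le\iota\le s^-$ with $\iota=s^-$ on $X$. For any $S\subseteq V$, summing the net inflows outside $S$ gives
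\[
\iota(V\setminus S)\le s^+(V\setminus S)+u(\text{scanned arcs leaving }S)+\vio .
\]
Consider the network of scanned arcs. Adding $\iota(S)\le s^-(S)$ to both sides shows that each of its cuts has capacity at least $c-\vio$. The inequality also shows that, if we keep only the sinks in $X$, each cut has capacity at least $s^-(X)-\vio$. By integrality, that capacity is at least $s^-(X)$.

So a first maximum flow computation saturates all sinks in $X$. A second one, in the residual network and with all sinks, extends this to a maximum flow. It takes no flow away from any sink.
\end{proof}

\begin{lemma}\label{lem:cut}
There is a set $S$ of vertices with closed gates such that $\cut(S)\le c+5m/\lambda+1/N$.
\end{lemma}

\begin{proof}
Give each arc of $H$ the weight $g+\ell/2$, and its reverse the weight $-g+\ell/2$. The certificate says that there is no negative cycle. Hence there are vertex potentials $p$, with $p(z)=0$, such that the drop $D(a)=p(\text{tail})-p(\text{head})$ satisfies $|D(a)-g(a)|\le\ell(a)/2$ on every arc. Thus
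\[
-\tfrac32w(\tilde x(a))-\beta_a\ \le\ D(a)\ \le\ \tfrac32w(u(a)-\tilde x(a))-\beta_a.
\]
For an open gate $(v,z)$ we have $u-\tilde x>\eta$, so $p(v)\le\frac32\lambda-3\lambda<-\lambda$. For a supply arc or inner arc, $|x-\tilde x|\le\xi/\ell$ and $\xi\le1/8$ give
\begin{equation}\label{eq:slack}
u(a)-x(a)\le2/D(a)\ \text{ if }D(a)>0,\qquad x(a)\le2/|D(a)|\ \text{ if }D(a)<0.
\end{equation}

Choose $\tau$ uniformly in $(-\lambda,0)$ and let $S=\{v\in X:p(v)>\tau\}$. All gates in $S$ are closed, so every arc leaving $S$ is either inner or a saturated outer arc. Summing~\eqref{eq:cons} over $S$ and using~\eqref{eq:c}, we get
\[
\cut(S)-c=\sum_{a\text{ leaves }S\cup\{z\}}(u(a)-x(a))+\sum_{a\text{ enters }S\cup\{z\}}x(a)+x(\text{gates of }X\setminus S),
\]
where the two sums range over supply arcs and inner arcs. Such an arc crosses the cut with probability at most $|D(a)|/\lambda$. It can only leave if $D(a)>0$, and only enter if $D(a)<0$. By~\eqref{eq:slack}, the two sums have expectation at most $2m/\lambda$. The last term is at most $3\eta m+\vio$.
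\end{proof}

\begin{theorem}\label{thm:local}
The local flow problem can be solved deterministically in time $\lambda W(f)N^{o(1)}$.
\end{theorem}

\begin{proof}
Run the exploration and take $f$ from Lemma~\ref{lem:flow}. Let $R$ minimise $\cut(R)$ among the sets of vertices with closed gates. All out-arcs of these vertices are known, so this is one minimum cut computation, with all other vertices merged into the sink side. By~\eqref{eq:err} and Lemmas~\ref{lem:flow} and~\ref{lem:cut}, $\err(f,R)\le5m/\lambda+2/N\le7m/\lambda$.

There are at most $2|X|$ supply arcs and gates. The inner arcs lie inside the full set. At most $|X|$ outer arcs are unsaturated, one per list, and at most $c\le|f|+1$ are saturated. So $m+c=\BigOh(W(f))$, which bounds both the error and the running time.
\end{proof}

\subparagraph{Related Work}
Running an interior point method on a growing graph is due to van den Brand, Liu and Sidford~\cite{BLS}, and was made almost linear in~\cite{CKLMP}. In those works the input decides which arcs arrive. Here the flow itself decides, through the gates.

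\section{Maintaining the Invariants}\label{sec:batch}

We now process a batch of updates. Call an edge \emph{split} if it has copies in both directions. Otherwise it is \emph{owned} by the tail of its copies. The endpoints of a split edge have the same level, and $v$ owns at most $d^+(v)/b$ edges. For each vertex $v$ we store:
\begin{enumerate}
\item[(a)] $d^+(v)$ and $\pi(v)$;
\item[(b)] its split edges, and the edges it owns;
\item[(c)] the edges at $v$ owned by a neighbour, in a search tree ordered by the level of the owner.
\end{enumerate}
We also keep all vertices in a search tree ordered by level. We measure the violation of tolerance $i$ by $\Psi_i=\Psi_i^++\Psi_i^-$, where
\[
\Psi_i^+=\sum_v\big(d^+(v)-\theta_{\pi(v)+i}\big)_+,\qquad
\Psi_i^-=\sum_v\big(\theta_{\pi(v)-i}-d^+(v)\big)_+ .
\]
The procedure $\textsc{Repair}(i)$, for $i\ge1$, consists of two sweeps. It solves local flow problems with $U=b$, $N=\poly(n)$ and $\lambda=\lceil C\log n\rceil$, for a large constant $C$.

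\paragraph{Upward sweep.}
Go through the levels $j$ in increasing order. Skip level $j$ unless one of its vertices has $d^+(v)>\theta_{j+i}$.
\begin{enumerate}
\item Form a network on the vertices of level $j$. Vertex $v$ has supply $d^+(v)-\theta_{j+i}$. The capacity of $(u,v)$ is the number of copies directed from $u$ to $v$.
\item Compute $f$ and $R$. For each unit of flow on an arc, reverse one corresponding copy.
\item Move $R$ to level $j+1$. Reverse every copy that now points from $R$ to level $j$.
\end{enumerate}

\paragraph{Downward sweep.}
Go through the levels $j$ in decreasing order. Skip level $j$ unless one of its vertices has $d^+(v)<\theta_{j-i}$.
\begin{enumerate}
\item Form a network on the vertices of level $j$. Vertex $v$ has supply $\theta_{j-i}-d^+(v)$. The capacity of $(v,u)$ is the number of copies directed from $u$ to $v$.
\item Compute $f$ and $R$. For each unit of flow on an arc, reverse one corresponding copy.
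\item Move $R$ to level $j-1$. Reverse every copy that now points from level $j$ to $R$.
\end{enumerate}

In both sweeps, Step 3 restores Invariant~\ref{inv:order}. The number of copies it reverses is the residual capacity leaving $R$. Levels stay in $\{0,\dots,J\}$: a raised vertex had $\theta_{j+i}\le d^+(v)\le bn$, and a level is only treated downwards if $j>i$.

\begin{lemma}\label{lem:repair}
Let $\Psi$ be the value of $\Psi_{i-1}$ before $\textsc{Repair}(i)$. The flows computed by the call have total size $\BigOh(\Psi\log n)$. After the call, $\Psi_i\le\Psi/2$.
\end{lemma}

\begin{proof}
Let $f_j$ be the flow at level $j$ in the sweep under consideration, and let $Y_j$ be its set of full vertices.

\subparagraph{Upward sweep: size.}
After Step 2, $Y_j$ consists of the level-$j$ vertices with $d^+(v)\ge\theta_{j+i}$. Let $g_j=\theta_{j+i}-\theta_{j+i-1}$, so that $g_j\ge1$ and $\theta_{j+i}\le2bg_j$. Let $A$ and $A'$ be the parts of $\Psi_{i-1}^+$ and $\Psi_i^+$ that come from levels the sweep has not yet finished. Both start at most $\Psi$.

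Step 2 does not increase $A$, because the sources lose $|f_j|$ and the sinks gain at most $|f_j|$. It lowers $A'$ by $|f_j|$. After Step 2, each vertex of $Y_j$ contributes at least $g_j$ to $A$. It either stays behind on a finished level, or is raised and contributes $g_j$ less. The reversals in Step 3 increase out-degrees only on the finished level. So neither $A$ nor $A'$ ever increases, and
\[
\sum_jg_j|Y_j|\le\Psi,\qquad\sum_j|f_j|\le\Psi .
\]
Moreover $d^+(Y_j)\le2bg_j|Y_j|+A'\le2bg_j|Y_j|+\Psi$. There are $\BigOh(b\log n)$ levels, so
\begin{equation}\label{eq:volume}
\sum_j\big(|f_j|+|Y_j|+d^+(Y_j)/b\big)=\BigOh(\Psi\log n).
\end{equation}
The set $Y_j$ spans at most $d^+(Y_j)/b$ edges of $G$, and each of them gives at most two arcs. So~\eqref{eq:volume} bounds the total size. The errors then sum to some $e=\BigOh(\Psi\log n)/\lambda$, and $e\le\Psi/6$ if $C$ is large.

\subparagraph{Upward sweep: effect.}
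A vertex that ends at level $j$ exceeds $\theta_{j+i}$ by at most its positive remaining supply plus the copies it received in Step 3. So $\Psi_i^+\le e$ after the sweep.

Step 2 does not increase $\Psi_{i-1}^-$, since sources stay at or above $\theta_{j+i}$. Raising a full vertex does not increase it either, since $\theta_{j+i}\ge\theta_{(j+1)-(i-1)}$. Each reversal in Step 3 adds at most one. So the downward sweep starts with $\Psi_{i-1}^-\le\Psi+e\le2\Psi$.

\subparagraph{Downward sweep.}
Now $Y_j$ consists of the level-$j$ vertices with $d^+(v)\le\theta_{j-i}$ after Step 2. Let $g_j=\theta_{j-i+1}-\theta_{j-i}$, so that $d^+(Y_j)/b\le g_j|Y_j|$. Let $A$ and $A'$ be the unfinished parts of $\Psi_{i-1}^-$ and $\Psi_i^-$.

As before, Step 2 does not increase $A$ and lowers $A'$ by $|f_j|$. Each vertex of $Y_j$ then removes at least $g_j$ from $A$, by staying behind or by being lowered. The reversals in Step 3 decrease out-degrees only on the finished level. So $\sum_jg_j|Y_j|\le2\Psi$ and $\sum_j|f_j|\le2\Psi$, and~\eqref{eq:volume} holds again. The errors sum to some $e'\le\Psi/6$, and $\Psi_i^-\le e'$ after the sweep.

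Step 2 does not increase $\Psi_i^+$, since sources stay at or below $\theta_{j-i}$. Lowering a full vertex does not increase it either, since $\theta_{j-i}\le\theta_{(j-1)+i}$. Each reversal in Step 3 adds at most one. In the end $\Psi_i\le e+2e'\le\Psi/2$.
\end{proof}

\begin{theorem}\label{thm:batch}
Suppose that the invariants hold with tolerance $i_0\le L-r$. We can apply any $B\le2^{K+2}$ updates, and restore the invariants with tolerance $i_0+r$, in deterministic worst-case time $\BigOh(B\cdot T(\eps))$.
\end{theorem}

\begin{proof}
Apply the updates, directing all copies of a new edge away from an endpoint of smaller or equal level. Invariant~\ref{inv:order} still holds, and $\Psi_{i_0}\le bB<2^r$. Call $\textsc{Repair}(i)$ for $i=i_0+1,\dots,i_0+r$. By Lemma~\ref{lem:repair} the violation halves each time. It is an integer, so it ends at zero.

\subparagraph{Time spent on flows.}
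The flows have total size $\BigOh(bB\log n)$. Theorem~\ref{thm:local} computes them in time $bBn^{o(1)}$, and Lemma~\ref{lem:simple} in time $b^2B\polylog n$. We use the better of the two bounds. Recall that $b=\BigOh(\eps^{-1}\log^2n)$.

\subparagraph{Time spent on the data structure.}
The networks are never built in full. In a downward sweep, the out-arcs of $v$ are its split edges together with one range of the tree (c). In an upward sweep they are its split edges together with those owned edges that lead to its own level. We filter the owned edges when $v$ is first read, and only full vertices are read. At that time, the vertices of $Y_j$ own at most $(d^+(Y_j)+|f_j|)/b$ edges, where $d^+$ is taken after Step 2.

In Step 3 we read the lists of $R$. Every arc found lies inside $Y_j$ or is counted in the error. After the reversals, a change of level affects only the entries of the edges that the vertex owns. By~\eqref{eq:volume}, all of this takes time $bB\polylog n$.

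Only a vertex whose out-degree or level has changed during the batch can violate tolerance $i_0$. At the start of a sweep we go through these vertices and put the violating ones in a priority queue ordered by level. During the sweep, only vertices of $R$ have to be added. This finds the levels that are not skipped, at the cost of another logarithmic factor.
\end{proof}

\section{A worst case algorithm}

Each batch uses up $r$ units of tolerance. We therefore arrange that every state is at most $K+1$ batches away from the empty graph. Batches of each size are processed in the background, in the manner of~\cite{NSW}.

\begin{theorem}\label{thm:worst}
There is a deterministic algorithm with preprocessing time $(n+1/\eps)\polylog n$ and worst-case update time $\BigOh(T(\eps))$ that provides the following after every update:
\begin{itemize}
\item a number between $\rho$ and $(1+\eps)\rho$;
\item a set $S$ of density at least $\rho/(1+\eps)$, which can be listed in time $|S|\polylog n$;
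\item a fractional orientation in which each $v$ has out-degree within a factor $1+\eps$ of $\rho^*(v)$. The weights of an edge and the out-degree of a vertex can be queried in time $\polylog n$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $G_t$ be the graph after $t$ updates. For $0\le k\le K$ and each multiple $t$ of $2^k$, we build a \emph{version} $D(k,t)$ of the data structure for $G_t$, with tolerance $(K-k+1)r$. For $t\le0$ this is the empty structure. The other versions come from Theorem~\ref{thm:batch}, applied to a parent.
\begin{itemize}
\item The parent of $D(K,t)$ is the empty structure, and the batch inserts the at most $2^K$ edges of $G_t$. We obtain these edges from $D(K,t-2^K)$ and a log of the recent updates.
\item For $k<K$, the parent of $D(k,t)$ is $D(k+1,t')$ with $t'=2^{k+1}(\lfloor t/2^{k+1}\rfloor-1)$. The batch consists of the updates after $t'$ up to $t$. Note that $2^{k+1}\le t-t'<2^{k+2}$.
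\end{itemize}
Building $D(k,t)$ takes time $\BigOh(2^kT(\eps))$. For $k\ge1$ we spread this work evenly over the updates $t+1,\dots,t+2^k$. We build $D(0,t)$ at the end of update $t$. In each case the parent is complete in time, because $t'+2^{k+1}\le t$.

A version does not copy its parent. It stores the memory cells it has written in a search tree, and reads all other cells through its $\BigOh(\log n)$ ancestors. This slows each memory access by $\BigOh(\log^2n)$. Completed versions never change. The version $D(k,t)$ is not needed after update $t+2^{k+3}$, and is then discarded in the background.

The work per update is $\BigOh(T(\eps))$ for each $k$, and the logarithmic factors are absorbed in $T(\eps)$. Queries are answered from $D(0,t)$, which has tolerance $L$. Theorem~\ref{thm:struct} gives the guarantees. If $G_t$ has no edges, we report density $0$.
\end{proof}

\section{Obtaining an explicit orientation}

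The algorithm above switches between versions, so many edges can change direction at once. We now keep a single structure, and round it by the method of Christiansen and Rotenberg~\cite{CR}. We use their result that a fully dynamic forest can be oriented with out-degree at most $2$ in polylogarithmic time per update.

\begin{theorem}\label{thm:explicit}
There is a deterministic algorithm with amortised update time $\BigOh(T(\eps))$ that explicitly maintains an orientation of $G$ in which each vertex $v$ has out-degree at most $(1+\eps)\rho^*(v)+2\le(1+\eps)\alpha+2$.
\end{theorem}

\begin{proof}
\emph{Scheduling.}
Every $2^K$ updates we rebuild from the empty structure, with one batch of insertions. The later updates are divided into at most $K$ batches according to the binary expansion of their number, as in the logarithmic method~\cite{BS}. We record all writes to memory. When batches merge, we undo them and process the merged batch by Theorem~\ref{thm:batch}. Each update takes part in $\BigOh(\log n)$ batches, and the tolerance is at most $L$.

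\emph{Rounding.}
As part of the structure we keep a forest $F$ of split edges. Between batches, every edge outside $F$ has at most one copy in one of its two directions. The copy counts on $F$ are stored in top trees~\cite{AHLT}. These can add a number along a path, and find the smallest count along a path, in worst-case time $\BigOh(\log n)$.

When a batch first reads or changes the counts of an edge, we take that edge out of $F$. At the end of the batch, we go through the touched edges that have at least two copies in each direction, and add them to $F$ one at a time. If an edge closes a cycle, we reverse the same number of copies on each edge around the cycle, until some edge has exactly one copy left in that direction. We remove that edge from $F$. No out-degree changes, and every edge on the cycle stays split, so both invariants are preserved. The cost is $\BigOh(\log n)$ per touched edge.

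Direct each edge outside $F$ like the majority of its copies. This majority is at least $b-1$, so $v$ gets at most $d^+(v)/(b-1)$ of these edges. After each update we pass the net changes to $F$, deletions first, to the forest orientation algorithm. This adds at most $2$ to each out-degree. Outside $F$, only edges whose stored data were written can change direction, so we can update the orientation explicitly within the time bound. Running everything with $\eps/2$ in place of $\eps$, Theorem~\ref{thm:struct} bounds the out-degree of $v$ by $\frac{b}{b-1}(1+\eps/2)\rho^*(v)+2\le(1+\eps)\rho^*(v)+2$.
\end{proof}

\begin{corollary}\label{cor:additive}
If the arboricity never exceeds a given $\alpha_{\max}\le n$, we can explicitly maintain an orientation with maximum out-degree at most $\lceil\rho\rceil+2$ in amortised time $\alpha_{\max}n^{o(1)}$.
\end{corollary}

\begin{proof}
Take $\eps=1/(2\alpha_{\max})$. Out-degrees are integers, and are at most $\rho+5/2$.
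\end{proof}

\section{Lower Bounds}

\subsection{Explicit orientations}

\begin{theorem}\label{thm:lbflips}
Let $\eps\le1/48$. There are arbitrarily long update sequences on $\BigOh(\eps^{-2})$ vertices on which every algorithm that maintains out-degree at most $(1+\eps)\alpha+2$ flips $\Omega(1/\eps)$ edges per update. This holds even if the algorithm knows the sequence in advance.
\end{theorem}

\begin{proof}
Let $q=\lceil4/\eps\rceil$ and $k=\lfloor1/(8\eps)\rfloor-3$. Take a clique $Z$ on $2q+1$ vertices, and sets $V_1,\dots,V_k$ of $q$ vertices each. Join consecutive sets completely. In the \emph{left state}, $V_1$ is also completely joined to $q$ vertices of $Z$. In the \emph{right state}, $V_k$ is joined to them instead.

Both graphs have an orientation with all out-degrees equal to $q$: orient $Z$ regularly and direct all other edges towards it. So their arboricity is at most $q+1$, and the algorithm's out-degrees are at most $q+\eps q+4\le q+2\eps q$.

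In the left state, the set $P=Z\cup V_1\cup\dots\cup V_j$ spans exactly $q|P|$ edges. So at most $2\eps q|P|\le q^2/4$ edges point from $V_j$ to $V_{j+1}$. In the right state, by symmetry, at least $3q^2/4$ do. Switching states takes $2q^2$ updates and forces $(k-1)q^2/2$ flips. We switch back and forth.
\end{proof}

\subsection{Estimating the density}

The \emph{$k$-Cycle hypothesis}~\cite{AHRVW,PVW} states that for every $\gamma>0$ there is a $k$ such that no algorithm, even a randomised one, detects a $k$-cycle in a directed graph with $m$ arcs in time $\BigOh(m^{2-\gamma})$.

\begin{theorem}\label{thm:lbcycle}
Assume the $k$-Cycle hypothesis, and let $0<\gamma<1$. No algorithm maintains a number between $\rho$ and $(1+\eps)\rho$, for all $\eps\ge1/(4n)$, with preprocessing time $n^{1+o(1)}$ and amortised update and query time $\eps^{-1+\gamma}n^{o(1)}$.
\end{theorem}

\begin{proof}
Fix $k\ge3$ and a directed graph with $m$ arcs and no isolated vertices. Colour its vertices at random with elements of $\mathbb Z_k$, and keep the arcs along which the colour increases by one. A given $k$-cycle survives with probability at least $k^{-k}$~\cite{AYZ}. Split each vertex $v$ of colour $0$ into $s_v$, which gets its out-arcs, and $t_v$, which gets its in-arcs. The result is acyclic, and a $k$-cycle has survived if and only if $s_v$ reaches $t_v$ for some $v$. Replace each out-list by a path of new vertices, so that all out-degrees are at most $2$.

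Add a regular tournament on $7$ vertices. Give every other vertex arcs to distinct tournament vertices until its out-degree is exactly $3$. Insert the underlying simple graph, which has $n=\BigOh(m)$ vertices and $3n$ edges, and set $\eps=1/(4n)$.

To test $v$, add one more edge from $s_v$ to the tournament, and delete one edge from $t_v$ to the tournament. If $s_v$ reaches $t_v$, then reversing such a path makes all out-degrees $3$, so $\rho\le3$. Otherwise the set $S$ reachable from $s_v$ spans $3|S|+1$ edges, so $\rho\ge3+1/n>3(1+\eps)$. One query distinguishes the two cases, and we then undo the two updates.

In total we make $\BigOh(m)$ updates and queries, which take time $m^{2-\gamma+o(1)}$. Repeating $\BigOh(k^k)$ times detects a $k$-cycle with constant probability. This works for every fixed $k$, and contradicts the hypothesis.
\end{proof}

Together with Theorems~\ref{thm:worst} and~\ref{thm:explicit}, these two bounds answer Question~\ref{q}.

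\subparagraph{Related Work}
Both lower bounds adapt known patterns. The first is a thickened form of the path that forces many flips in exact orientations~\cite{BF}; a bound of the same kind for exact load balancing appears in~\cite{BHR}. The step from cycles to reachability in the second follows~\cite{PVW}. Polynomial conditional lower bounds for exact dynamic densest subgraph go back to~\cite{HKNS}.

\end{document}
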